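\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\eps{\varepsilon}
\def\oeps{\Omega^\eps}
\def\R{\mathbb{R}}
\def\loc{{\rm loc}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1 step}\par}

\title{A semilinear elliptic equation with a singular absorption at $u=0$:\\ the critical exponent for regularity and homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the nonnegative weak solutions of problems modelled on
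$$
-\Delta u=\Big(l(x)-\frac{f(x)}{u^\gamma}\Big)\chi_{\{u>0\}}\ \mbox{ in }\Omega,\qquad u=0\ \mbox{ on }\partial\Omega,
$$
where $\Omega\subset\R^N$ and $f\geq0$ is bounded. Their behaviour changes at the exponent $\gamma_N=b_N/(2-b_N)$, where $N-b_N$ is the supremum of the Hausdorff dimensions of the harmonic measures in $\R^N$.

When $\gamma<\gamma_N$, every weak solution is $C^{1,(1-\gamma)/(1+\gamma)}$, and homogenization in a domain with many small holes gives the same strange term as in the linear case. When $N\geq3$ and $\gamma>\gamma_N$, there are solutions of finite energy which are discontinuous almost everywhere on their positivity set, and the singularity produces an arbitrary strange term $\mu u$ in a domain without holes. The first regime contains every $\gamma<1$ if $N=2$, but not if $N\geq3$.

\medskip\noindent{\it Keywords:} singular absorption, homogenization, strange term, regularity, harmonic measure.
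\end{abstract}

\section{Introduction}

This paper is concerned with the problem
\begin{equation}\label{P}
\begin{cases}
u\geq0&\mbox{in }\Omega,\\
-\Delta u=F(x,u)&\mbox{in }\Omega,\\
u=0&\mbox{on }\partial\Omega,
\end{cases}
\end{equation}
where $|F(x,s)|$ may be as large as $s^{-\gamma}$ for small $s>0$, and where $F(x,u)$ is understood to be zero on $\{u=0\}$.

In \cite{GMM1}, D.~Giachetti, P.J.~Mart\'inez-Aparicio and F.~Murat pose such problems in the perforated domains of D.~Cioranescu and F.~Murat \cite{CM}. They ask whether the singularity, which is active on the boundary of every hole, modifies the homogenized equation. They prove that it does not when $F\geq0$ and $\gamma\leq1$, and in \cite{GMM2} they remove the restriction on $\gamma$. For existence results with a singular source we refer to \cite{CRT,BO}. J.~Casado-D\'iaz and F.~Murat \cite{CDM} obtain existence and stability for right-hand sides which change sign but are nonnegative at $s=0$.

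The proof in \cite{GMM1} rests on an upper bound for $\int_{\{u\leq\delta\}}F(x,u)\varphi$. This bound is of no use when $F(x,s)\to-\infty$ as $s\to0$, that is, for a singular absorption. The model equation
\begin{equation}\label{AP}
\Delta u=u^{-\gamma}\chi_{\{u>0\}}
\end{equation}
is the equation of H.W.~Alt and D.~Phillips \cite{AlP} when $\gamma<1$, and the equation of thin film rupture when $\gamma>1$. Its regularity theory concerns particular solutions: minimizers \cite{Ph1}, limits of regularized problems \cite{Ph2,DM}, or stationary solutions \cite{DWW}. For general solutions of finite energy, \cite{DP} bounds the dimension of the zero set.

We answer the question of \cite{GMM1} for singular absorptions, and at the same time we decide when all the weak solutions are regular. The answer depends on Bourgain's constant $b_N$, whose definition is recalled in Section~2, through
$$
\gamma_N=\frac{b_N}{2-b_N}.
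$$
\begin{itemize}
\item If $\gamma<\gamma_N$, every nonnegative weak solution of $u^\gamma|\Delta u|\leq K$ has the optimal regularity $C^{1,(1-\gamma)/(1+\gamma)}$ (Theorem~\ref{reg}). Moreover the singular absorption leaves the strange term unchanged (Theorem~\ref{hom}).
\item If $N\geq3$ and $\gamma>\gamma_N$, both results fail, already for \eqref{AP}. Positive continuous solutions of $-\Delta u+\mu u=F(x,u)$, with $\mu\geq0$ arbitrary, are weak limits of solutions of the {\it fixed} equation $-\Delta u=F(x,u)$ in the {\it fixed} domain $\Omega$ (Theorem~\ref{wild}).
\end{itemize}
The theorems of P.W.~Jones and T.~Wolff \cite{JW}, J.~Bourgain \cite{Bou} and T.~Wolff \cite{W} give $\gamma_2=1$ and $0<\gamma_N<1$ for $N\geq3$. Thus a mild singularity can create a strange term in space, whereas in the plane no exponent $\gamma<1$ can.

Let us explain why harmonic measure appears. At a scale $r$, the term $u^{-\gamma}$ matters only where $u\lesssim r^\beta$, with $\beta=2/(1+\gamma)$. A solution which is much larger than this looks like a Green function, and $\Delta u$ looks like a harmonic measure. The singular term can therefore absorb the flux only if this measure spreads until balls of radius $r$ have mass $r^{N-2+\beta}$. This requires $N-2+\beta\leq N-b_N$.

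The definition of $b_N$ is qualitative, and it has no analogue for the packing dimension \cite{GM}. Our first task is to turn it into an estimate which is uniform over all nonnegative subharmonic functions (Propositions~\ref{decay} and \ref{key}). We do so by compactness and by a selection of scales in the spirit of Pliss' lemma \cite{Pl}. Above $\gamma_N$ we iterate the construction of \cite{CM}, replacing each hole by a small cell in which the singular term absorbs a fixed fraction of the flux. The scheme of reducing a defect step by step is that of convex integration \cite{MS}, and the outcome recalls the discontinuous harmonic maps of T.~Rivi\`ere \cite{R}.

We work with the Laplacian only, and the case $\gamma=\gamma_N$, $N\geq3$, remains open.

Sections~2 and 3 contain the assumptions and the definition of a solution. The results are stated in Sections~4 and 5. The a priori estimates are proved in Section~6, the results for $\gamma<\gamma_N$ in Section~7, and the result for $\gamma>\gamma_N$ in Section~8.

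\section{Assumptions}

Throughout, $\Omega$ is a bounded open subset of $\R^N$, $N\geq2$. The function $F:\Omega\times\,]0,+\infty[\,\to\R$ is measurable in $x$ and continuous in $s$, and we set $F(x,0)=0$. In the homogenization theorem we assume that
\begin{equation}\label{H}
\begin{cases}
-Ks^{-\gamma}-l(x)\leq F(x,s)\leq l(x)\quad\mbox{a.e. }x\in\Omega,\ \forall s>0,\\
\mbox{with }K>0,\quad\gamma>0,\quad l\in L^1(\Omega)\cap H^{-1}(\Omega),\quad l\geq0.
\end{cases}
\end{equation}
No monotonicity is required.

\medskip\noindent{\bf The critical exponent}

The dimension of a measure is the least Hausdorff dimension of a Borel set which carries it. Let $N-b_N$ be the supremum of the dimensions of the harmonic measures of the bounded domains of $\R^N$. (By exhaustion, unbounded domains give the same supremum.) One has $b_2=1$ by \cite{JW}, and $0<b_N<1$ for $N\geq3$ by \cite{Bou,W}. We set
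\begin{equation}\label{crit}
\gamma_N=\frac{b_N}{2-b_N},\qquad\beta=\frac2{1+\gamma},\qquad\mbox{so that}\quad\gamma<\gamma_N\iff\beta>2-b_N.
\end{equation}
The recent preprint \cite{gap} gives $b_N\geq2/3$, hence $\gamma_N\geq1/2$, in every dimension. Our proofs do not use this bound.

\medskip\noindent{\bf Notation and facts from potential theory}

We write $B_r=B(0,r)$, and $G_B\nu$ for the Green potential of $\nu$ in a ball $B$. For the following classical facts see \cite{AG}.

Let $v\geq0$ be subharmonic (hence upper semicontinuous), let $\omega=\Delta v$, and let $M(x,r)$ be the mean value of $v$ on $\partial B(x,r)$. Then
\begin{equation}\label{mean}
M(x,r)=v(x)+c_N\int_0^r\omega(B(x,t))\,t^{1-N}dt,
\end{equation}
and, with $C=C(N)$,
\begin{equation}\label{mean2}
\begin{cases}
\displaystyle\sup_{B(x,r/2)}v+r^{2-N}\omega(B(x,r/2))\leq CM(x,r),\\
M(x,r)-M(x,r/2)\leq Cr^{2-N}\omega(B(x,r)).
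\end{cases}
\end{equation}
The function $v$ is quasi-continuous and belongs to $H^1_\loc$, so $\omega$ does not charge sets of zero capacity. A sequence of such functions which is bounded in $L^1$ has a subsequence which converges in $L^1_\loc$ to a subharmonic function.

If $\mathcal O$ is a bounded domain and $x_0\in\mathcal O$, the Green function with pole $x_0$ extends to a nonnegative subharmonic function $G$ on $\R^N\setminus\{x_0\}$. This extension vanishes quasi-everywhere outside $\mathcal O$, and on $\R^N\setminus\{x_0\}$ its Laplacian is the harmonic measure of $\mathcal O$ with pole $x_0$.

\section{Definition of a solution}

Together with \eqref{P} we consider
\begin{equation}\label{Pmu}
u\geq0\mbox{ in }\Omega,\qquad-\Delta u+\mu u=F(x,u)\mbox{ in }\Omega,\qquad u=0\mbox{ on }\partial\Omega,
\end{equation}
where $\mu\geq0$ is a Radon measure which does not charge sets of zero capacity. Functions of $H^1_0(\Omega)$ are taken quasi-continuous.

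\begin{definition}\label{sol}
A solution to \eqref{Pmu} is a function $u\in H^1_0(\Omega)\cap L^1_\loc(\Omega;d\mu)$, $u\geq0$, such that $F(x,u)\in L^1_\loc(\Omega)$ and the equation holds in $\mathcal D'(\Omega)$. Problem \eqref{P} is the case $\mu=0$.
\end{definition}

\begin{remark}\label{test}
Assume \eqref{H} and let $u$ solve \eqref{P}. Then $l-F(x,u)=l+\Delta u$ is a nonnegative element of $H^{-1}(\Omega)$, and so it acts on $H^1_0(\Omega)$ by integration. Hence
$$
F(x,u)\varphi\in L^1(\Omega)\quad\mbox{and}\quad\int_\Omega DuD\varphi=\int_\Omega F(x,u)\varphi\qquad\forall\varphi\in H^1_0(\Omega).
$$
This is the formulation used in \cite{GMM1}. The convention $F(x,0)=0$ agrees with Proposition~3.4 of that paper.
\end{remark}

\section{Statement of the regularity result}

\begin{theorem}[Regularity]\label{reg}
Let $0<\gamma<\gamma_N$. Let $u\in L^1(\Omega)$ satisfy
$$
u\geq0,\qquad\Delta u\in L^1_\loc(\Omega),\qquad u^\gamma|\Delta u|\leq K\ \mbox{ a.e. in }\Omega.
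$$
Then for every open set $\Omega'\subset\subset\Omega$,
$$
\|u\|_{C^{1,\beta-1}(\Omega')}\leq C\qquad\mbox{and}\qquad|Du|^2\leq Cu^{1-\gamma}\ \mbox{ in }\Omega',
$$
where $C$ depends only on $N$, $\gamma$, $K$, $\Omega$, $\Omega'$ and a bound on $\|u\|_{L^1(\Omega)}$.
\end{theorem}

\begin{remark}
The function $(x_N^+)^\beta$ shows that the exponent $\beta-1=\frac{1-\gamma}{1+\gamma}$ is optimal. There is no sign condition in Theorem~\ref{reg}, which therefore applies to $F=f(x)s^{-\gamma}$ for any $f\in L^\infty(\Omega)$.
\end{remark}

\section{Statements of the homogenization results}

\subsection{The perforated domains}

Let $\oeps\subset\Omega$ be open sets. Extending functions by zero, we regard $H^1_0(\oeps)$ as a subspace of $H^1_0(\Omega)$. As in \cite{CM,GMM1}, we assume that there are $w^\eps\in H^1(\Omega)$ and $\mu^\eps,\mu\in H^{-1}(\Omega)$ such that
\begin{equation}\label{CM}
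\begin{cases}
0\leq w^\eps\leq1,\qquad w^\eps\phi\in H^1_0(\oeps)\quad\forall\phi\in\mathcal D(\Omega),\\
w^\eps\rightharpoonup1\mbox{ in }H^1(\Omega)\mbox{ weakly and a.e.},\qquad\mu^\eps\to\mu\mbox{ in }H^{-1}(\Omega)\mbox{ strongly},\\
\int_\Omega Dw^\eps Dz=\langle\mu^\eps,z\rangle\quad\forall z\in H^1_0(\oeps).
\end{cases}
\end{equation}
Then $\mu$ is a nonnegative measure \cite[Section~5.1]{GMM1}. For $N\geq3$ the model case is an $\eps$-periodic array of balls of radius $\eps^{N/(N-2)}$. The choice $\oeps=\Omega$, $w^\eps=1$, $\mu=0$ is also allowed.

\subsection{Below the critical exponent}

\begin{theorem}[Homogenization and stability]\label{hom}
Let $0<\gamma<\gamma_N$ and assume \eqref{CM}. Let $F^\eps$ and $F$ satisfy \eqref{H} with the same $K$, $\gamma$ and $l$, and assume that for a.e. $x\in\Omega$,
$$
F^\eps(x,s^\eps)\to F(x,s)\quad\mbox{whenever }s^\eps\to s>0.
$$
Let $u^\eps$ be any solution to \eqref{P} in $\oeps$ with right-hand side $F^\eps$. Then $u^\eps$ is bounded in $H^1_0(\Omega)$, and each of its weak limit points is a solution to \eqref{Pmu}.
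\end{theorem}

\subsection{Above the critical exponent}

\begin{theorem}[A strange term without holes]\label{wild}
Let $N\geq3$ and $\gamma>\gamma_N$. Let $F(x,s)=l(x)-f(x)s^{-\gamma}$ for $s>0$, where $l\geq0$ and $f>0$ are continuous in $\Omega$. Let $u^0\in H^1(\Omega)$ be bounded, continuous and positive in $\Omega$, and assume that
$$
-\Delta u^0+\mu u^0=F(x,u^0)\quad\mbox{in }\mathcal D'(\Omega)
$$
for some measure $\mu\geq0$ with $\int_\Omega u^0d\mu<+\infty$. Then there exist uniformly bounded functions $u_n\geq0$ such that $F(x,u_n)\in L^1_\loc(\Omega)$ and
$$
-\Delta u_n=F(x,u_n)\ \mbox{ in }\mathcal D'(\Omega),\qquad u_n-u^0\rightharpoonup0\ \mbox{ in }H^1_0(\Omega)\mbox{ weakly}.
$$
Moreover the essential infimum of $u_n$ is zero on every open set which meets $\supp\mu$. If $\gamma\geq1$, then $u_n>0$ a.e. in $\Omega$.
\end{theorem}

\begin{remark}
Theorem~\ref{hom} is therefore false for $N\geq3$ and $\gamma>\gamma_N$, even when $\oeps=\Omega$ and $F^\eps=F$. Indeed, take $\Omega=B_1$, $u^0=1-|x|^2$, $f=(u^0)^\gamma$ and $l=2N+2$, so that $\mu u^0=1$. When $\gamma_N<\gamma<1$ one can also take $f=1$ and $u^0=A(1-|x|^2)^\beta$, first choosing $A$ large and then $l$ a large constant.
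\end{remark}

Applying Theorem~\ref{reg}, and Theorem~\ref{wild} with $l=0$, $f=1$, $u^0=1+|x|^2$, we obtain:

\begin{corollary}
Let $N\geq3$. If $\gamma<\gamma_N$, every nonnegative distributional solution to \eqref{AP} is $C^{1,\beta-1}_\loc$. If $\gamma>\gamma_N$, equation \eqref{AP} has a nonnegative solution $u\in H^1(B_1)\cap L^\infty(B_1)$, equal to $2$ on $\partial B_1$, whose essential infimum on every ball is zero.
\end{corollary}

\section{A priori estimates}

In this Section we keep the notation $\omega=\Delta v$ and $M(x,r)$ of Section~2, and we set $r_n=2^{-n}$. Note that $2-b_N\geq1$.

\begin{lemma}\label{null}
Let $\alpha>2-b_N$, and let $v\geq0$ be subharmonic near a compact set $E$. If $v\leq Cr^\alpha$ on $B(x,r)$ for all $x\in E$ and all small $r$, then $\omega(E)=0$.
\end{lemma}

\begin{proof}
Splitting $E$, we may assume that $E\subset B'\subset\subset B$, where $B'$ and $B$ are concentric balls and $v$ is subharmonic in $B$. Let $\mathcal O$ be the component of $B\setminus E$ which contains $B\setminus B'$, and let $G$ be its Green function with a pole outside $\overline{B'}$. The function $G$ is harmonic in $B'\setminus E$, and $v$ tends to $0$ at the points of $E$. By the maximum principle, $z=AG-v\geq0$ in $B'$ for $A$ large. Moreover $z=0$ quasi-everywhere on $E$.

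For $\phi\in\mathcal D(B')$, $\phi\geq0$, and $\delta>0$, we have
$$
\int\phi\,(1-z/\delta)^+\,d(\Delta z)\geq-\int(1-z/\delta)^+DzD\phi .
$$
The right-hand side tends to $0$ with $\delta$. Hence the restriction of $\Delta z$ to $\{z=0\}$ is nonnegative (this is Grishin's lemma), and $\omega\leq A\Delta G$ on $E$. By the definition of $b_N$, the restriction of $\omega$ to $E$ is thus carried by a set of zero $\mathcal H^{N-2+\alpha}$ measure. By \eqref{mean2}, $\omega(B(x,r))\leq Cr^{N-2+\alpha}$ for $x\in E$, so this restriction vanishes on such a set.
\end{proof}

\begin{lemma}\label{comp}
Let $\alpha>2-b_N$ and $\tau>0$. There is an integer $J\geq3$ with the following property. If $v\geq0$ is subharmonic in $B_2$ and
$$
P=\{x\in\overline B_{1/8}:\ M(x,r_j)\leq r_j^\alpha M(x,1)\mbox{ for }1\leq j\leq J\},
$$
then $\omega(\{\dist(\cdot,P)<r_J\})\leq\tau\,\omega(B_2)$.
\end{lemma}

\begin{proof}
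Otherwise there is for every $J$ a counterexample $v_J$, which we normalize by $\omega_J(B_2)=1$. For $x\in P_J$, the condition with $j=1$ and \eqref{mean2} give
$$
M(x,1)\leq2\big(M(x,1)-M(x,1/2)\big)\leq C.
$$
Hence $v_J\leq C$ in $B_{3/8}$, and $v_J\leq Cr_j^\alpha$ in $B(x,r_{j+1})$ for $x\in P_J$ and $j\leq J$. Along a subsequence, $v_J$ converges in $L^1_\loc(B_{3/8})$ to a subharmonic function $v\geq0$, and $\overline{P_J}$ converges to a compact set $E$ in the Hausdorff distance. Then $v$ and $E$ satisfy the assumption of Lemma~\ref{null}. But $\omega_J\rightharpoonup\omega$, so every small closed neighbourhood of $E$ has $\omega$-measure at least $\tau$. Thus $\omega(E)\geq\tau$, a contradiction.
\end{proof}

\begin{proposition}\label{decay}
Let $\alpha'>2-b_N$. There are $\theta,C>0$, depending only on $N$ and $\alpha'$, such that every subharmonic function $v$ in $B_4$ with $0\leq v\leq1$ satisfies
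\begin{equation}\label{S}
\omega\big(\{x\in B_1:\ M(x,r_L)\leq r_L^{\alpha'}\}\big)\leq Cr_L^\theta\qquad\forall L\in\mathbb N.
\end{equation}
\end{proposition}

\begin{proof}
Write $\alpha'=\alpha+2\sigma$ with $\alpha>2-b_N$ and $\sigma>0$. Let $T$ be a positive integer, to be fixed below, and let $J$ be given by Lemma~\ref{comp} for $\tau=2^{-T}$.

For $x\in B_1\cap\supp\omega$, the numbers $Y_n(x)=-\log_2M(x,r_n)$ are finite and nondecreasing in $n$. We call $n$ {\it fast} for $x$ if $Y_{n+j}-Y_n\geq\alpha j$ for $1\leq j\leq J$, and we set
$$
t_n(x)=\begin{cases}\max\{T,\lceil Y_{n+1}-Y_n\rceil\}&\mbox{if $n$ is fast for $x$},\\0&\mbox{otherwise}.\end{cases}
$$

\step{First}
For $S\subset B_1\cap\supp\omega$ let $m_n(S)=\omega(\{\dist(\cdot,S)<2r_n\})$. We claim that, with $C_0=C_0(N)$,
\begin{equation}\label{block}
m_{n+J+1}(S)\leq C_02^{-t}m_n(S)\quad\mbox{if $t_n$ is equal to a constant $t\geq T$ on $S$}.
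\end{equation}
Let $(x_i)$ be a maximal $r_n/8$-separated subset of $S$. The balls $B(x_i,2r_n)$ have bounded overlap, so $\sum_i\omega(B(x_i,2r_n))\leq Cm_n(S)$. If $t=T$, we obtain \eqref{block} by applying Lemma~\ref{comp} to each function $v(x_i+r_n\,\cdot)$. If $t>T$, the balls $B(x_i,r_n/4)$ cover $\{\dist(\cdot,S)<r_{n+J}\}$, and $M(x_i,r_{n+1})\leq2^{1-t}M(x_i,r_n)$. By \eqref{mean2},
$$
\omega(B(x_i,r_n/4))\leq C2^{-t}r_n^{N-2}\big(M(x_i,r_n)-M(x_i,r_{n+1})\big)\leq C2^{-t}\omega(B(x_i,r_n)),
$$
and \eqref{block} follows again.

\step{Second}
Fix $T$ such that $1+C_0\sum_{t\geq T}2^{-t/2}\leq2^{\sigma/4}$. Let $I$ be the intersection of $\{0,\dots,L-1\}$ with a residue class modulo $J+1$. Prescribe the values of $t_n$ for $n\in I$, and let $S$ be the set where these values are taken. The sequence $m_n(S)$ is nonincreasing, and $\omega(S)\leq m_n(S)\leq\omega(B_3)\leq C$. Hence \eqref{block} gives
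$$
\omega(S)\leq C\prod_{n\in I,\ t_n\neq0}C_02^{-t_n}.
$$
Summing over all the prescriptions, we obtain
\begin{equation}\label{expo}
\int_{B_1}2^{\frac12\sum_{n\in I}t_n}\,d\omega\leq C2^{\frac\sigma4\#I}\leq C2^{\frac{\sigma L}{4(J+1)}}.
\end{equation}

\step{Third}
Starting from $n=0$, move from $n$ to $n+1$ if $n$ is fast. Otherwise move to some $n+j$, $1\leq j\leq J$, such that $Y_{n+j}-Y_n<\alpha j$. Stopping as soon as $n\geq L$, we see that
$$
Y_L-Y_0\leq\alpha(L+J)+\sum_{n<L}t_n.
$$
By \eqref{mean2} and a covering by boundedly many balls of radius $1/2$, the set $\{Y_0\geq\sigma L\}$ has $\omega$-measure at most $C2^{-\sigma L}$. At the other points of the set in \eqref{S} we have $\sum_{n<L}t_n\geq\sigma L-\alpha J$. At such a point, $\sum_{n\in I}t_n\geq\frac{\sigma L}{J+1}-\alpha$ for one of the $J+1$ classes $I$. Chebyshev's inequality and \eqref{expo} now give \eqref{S} with $\theta=\frac\sigma{4(J+1)}$.
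\end{proof}

The next estimate plays here the role of Proposition~6.2 of \cite{GMM1}.

\begin{proposition}[Control of the singular absorption]\label{key}
Let $0<\gamma<\gamma_N$. There are $\theta\in\,]0,1/2[$ and $C>0$, depending only on $N$ and $\gamma$, with the following property. If $v$ is subharmonic in $B_4$ with $0\leq v\leq1$, and if $a\geq0$ and $\eta>0$ satisfy $a\,dx\leq\Delta v$ and $av^\gamma\leq\eta$ a.e., then
$$
\int_{B_1}a\leq C\eta^\theta.
$$
\end{proposition}

\begin{proof}
Since $\omega(B_2)\leq C$, we may assume that $\eta$ is small. By \eqref{crit} we can fix $\alpha'$ with $2-b_N<\alpha'<\beta$. Then $\lambda=2-\alpha'(1+\gamma)>0$ and $\alpha'\gamma<1$. Let $X$ be the set of $x\in B_1$ such that
$$
a(x)<\eta^{1/2}r_n^{\lambda-N}\omega(B(x,r_n))\quad\mbox{for some }n\geq0.
$$
By Fubini's theorem, $\int_Xa\leq C\eta^{1/2}\sum_nr_n^\lambda\leq C\eta^{1/2}$. For $x\in B_1\setminus X$, \eqref{mean} gives
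\begin{equation}\label{Mv}
M(x,r_L)\leq v(x)+C\eta^{-1/2}r_L^{2-\lambda}a(x)\qquad\forall L\geq0.
\end{equation}

Choose $L_0$ with $r_{L_0}\leq\eta^{1/2}<2r_{L_0}$. On $\{2v>r_{L_0}^{\alpha'}\}$ we have $a\leq C\eta/r_{L_0}\leq C\eta^{1/2}$. Consider now almost any other point $x\in B_1\setminus X$. If $v(x)>0$, there is $L\geq L_0$ with $r_{L+1}^{\alpha'}<2v(x)\leq r_L^{\alpha'}$. Then $a(x)\leq C\eta r_L^{-\alpha'\gamma}$, and \eqref{Mv} yields
$$
M(x,r_L)\leq\big(\tfrac12+C\eta^{1/2}\big)r_L^{\alpha'}\leq r_L^{\alpha'}.
$$
If $v(x)=0$, the inequality $M(x,r_L)\leq r_L^{\alpha'}$ holds for all large $L$, because $2-\lambda>\alpha'$. Summing \eqref{S} over $L\geq L_0$ completes the proof.
\end{proof}

In order to deal with sources we use a subharmonic minorant.

\begin{lemma}\label{minor}
Let $B=B(x_0,R)$. Let $u\geq0$ and $l\geq0$ be integrable near $\overline B$, and assume that $m=\Delta u+l$ is a nonnegative measure there. Then there is a subharmonic function $v$ in $B$ such that $0\leq v\leq u$ a.e., $\Delta v\leq m$, and, for every $s>0$,
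\begin{gather}
u-v\leq s+G_B(l\chi_{\{u\geq s\}})\quad\mbox{a.e. in }B,\label{m1}\\
\big(\tfrac12m-\Delta v\big)^+(B(x_0,R/2))\leq2\int_{B\cap(\{u\leq s\}\cup\{R^2l\geq s\})}l.\label{m2}
\end{gather}
\end{lemma}

\begin{proof}
Assume first that $u$ and $l$ are smooth and that $u>0$. With $V=m/u\geq0$ we have $-\Delta u+Vu=l$. Let $v$ solve $-\Delta v+Vv=0$ in $B$, $v=u$ on $\partial B$. Then $0\leq v\leq u$ and $0\leq\Delta v\leq m$. The function $z=u-v$ solves $-\Delta z+Vz=l$ and vanishes on $\partial B$. On $\{z>s\}$ we have $-\Delta z\leq l\chi_{\{u\geq s\}}$, which gives \eqref{m1}.

Write $l=l_1+l_2$ with $l_1=l\chi_{\{u>s,\,R^2l<s\}}$, and let $z=z_1+z_2$ be the corresponding decomposition. Then $z_1\leq G_Bl_1\leq s/4$. On $\{z_1>u/2\}$ we therefore have $l_1=0$, so this set is empty by the maximum principle. Hence $\frac12m-\Delta v=V(z-u/2)\leq Vz_2$. Testing the equation of $z_2$ with $R^2-|x-x_0|^2$ gives \eqref{m2}.

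In general we apply this to $u*\rho_k+1/k$ and $l*\rho_k$, where the $\rho_k$ are mollifiers, and we extract a subsequence of the functions $v_k$ which converges in $L^1_\loc(B)$. The left-hand side of \eqref{m2} is lower semicontinuous. The right-hand sides of \eqref{m1} and \eqref{m2} pass to the upper limit, since the data converge in $L^1$ and a.e. and the sets involved are defined by non-strict inequalities.
\end{proof}

\section{Proofs of the regularity Theorem~\ref{reg} and of the homogenization Theorem~\ref{hom}}

\begin{proof}[{\bf Proof of Theorem~\ref{reg}}]
Multiplying $u$ by a constant, we may assume that $K=1$.

\step{First}
In a ball $B(x,4r)\subset\subset\Omega$, apply Lemma~\ref{minor} with $l=(\Delta u)^-$ and $s=r^\beta$. Since $2-\beta\gamma=\beta$, we obtain a subharmonic function $v\geq0$ with
\begin{equation}\label{uv}
0\leq u-v\leq Cr^\beta,\qquad0\leq\Delta v\leq(\Delta u)^+,\qquad v^\gamma\Delta v\leq1.
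\end{equation}
Let $A(r)$ and $S(r)$ be the mean value and the essential supremum of $u$ on $B(x,r)$. The mean value inequality for $v$ gives
\begin{equation}\label{SA}
S(r/2)\leq2^NA(r)+Cr^\beta.
\end{equation}
In particular $u$ is locally bounded in terms of $\|u\|_{L^1(\Omega)}$.

\step{Second}
Let $S>S(4r)$. We apply Proposition~\ref{key} to $v(x+r\,\cdot)/S$, with $a$ equal to its Laplacian and $\eta=(r^\beta/S)^{1+\gamma}$. With $\kappa=\theta(1+\gamma)\in\,]0,1[$, this gives
$$
r^{2-N}\int_{B(x,r)}\Delta v\leq CS^{1-\kappa}r^{\beta\kappa}.
$$
By \eqref{mean2}, the left-hand side controls the difference between the mean values of $v$ on $B(x,r)$ and on $B(x,r/2)$. Thus, by \eqref{uv},
$$
|A(r)-A(r/2)|\leq Cr^\beta+CS^{1-\kappa}r^{\beta\kappa}.
$$
The same inequality holds at the radii $r/2,r/4,\dots$ with the same $S$. Summing, we obtain at every Lebesgue point $x$
$$
A(r)\leq u(x)+Cr^\beta+CS(4r)^{1-\kappa}r^{\beta\kappa}.
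$$
By \eqref{SA} and Young's inequality, $S(r/2)\leq8^{-2}S(4r)+C(u(x)+r^\beta)$. Since $\beta<2$, iteration gives
\begin{equation}\label{harn}
u(y)\leq C_1\big(u(x)+|x-y|^\beta\big)
\end{equation}
for all Lebesgue points $x,y$ in a fixed neighbourhood of $\overline{\Omega'}$.

\step{Third}
Let $\rho(x)=c\,u(x)^{1/\beta}$ with $c$ small. If $x\in\Omega'$ is a Lebesgue point with $u(x)>0$, \eqref{harn} shows that $u$ is comparable to $\rho(x)^\beta$ on $B(x,2\rho(x))$. Hence $|\Delta u|\leq C\rho(x)^{\beta-2}$ on this ball, and interior estimates give
$$
|Du(x)|\leq C\rho(x)^{\beta-1},\qquad[Du]_{C^{0,\beta-1}(B(x,\rho(x)))}\leq C.
$$
The first inequality also holds a.e. on $\{u=0\}$, since $u\in W^{1,1}_\loc(\Omega)$, and it is the required gradient bound. To estimate $|Du(x)-Du(y)|$, use the second inequality if $|x-y|<\max\{\rho(x),\rho(y)\}$, and the first one otherwise.
\end{proof}

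\begin{proof}[{\bf Proof of Theorem~\ref{hom}}]\mbox{}

\step{First}
Set $f^\eps=F^\eps(x,u^\eps)$, which vanishes on $\{u^\eps=0\}$. By Remark~\ref{test} we may use $u^\eps$ as test function. This gives $\int|Du^\eps|^2\leq\int lu^\eps$, so $u^\eps$ is bounded in $H^1_0(\Omega)$. Next we use $\phi\min\{u^\eps/\delta,1\}$, with $\phi\geq0$ smooth in $\R^N$, and let $\delta\to0$. Taking first $\phi=1$ and then $\phi\in\mathcal D(\Omega)$, we obtain
\begin{equation}\label{L1}
\|f^\eps\|_{L^1(\Omega)}\leq2\|l\|_{L^1(\Omega)},\qquad\Delta u^\eps+l\geq l-f^\eps\geq0\ \mbox{ in }\mathcal D'(\Omega).
\end{equation}

Consider a subsequence such that $u^\eps\rightharpoonup u^0$ in $H^1_0(\Omega)$ weakly and a.e. Fatou's lemma on $\{u^0>0\}$ gives $F(x,u^0)\in L^1(\Omega)$. We may assume that $f^\eps w^\eps-F(x,u^0)$ converges weakly to a measure $\sigma$. For $\phi\in\mathcal D(\Omega)$, the test function $w^\eps\phi$ and \eqref{CM} give
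$$
\int w^\eps Du^\eps D\phi+\langle\mu^\eps,\phi u^\eps\rangle-\int u^\eps Dw^\eps D\phi=\int f^\eps w^\eps\phi .
$$
Passing to the limit, we find
\begin{equation}\label{lim}
-\Delta u^0+\mu u^0=F(x,u^0)+\sigma\quad\mbox{in }\mathcal D'(\Omega).
\end{equation}
Here $u^0\in L^1(\Omega;d\mu)$, since $\mu$ is a nonnegative element of $H^{-1}(\Omega)$. It remains to prove that $\sigma=0$.

\step{Second}
Let $a^\eps=(-f^\eps-l)^+$. By \eqref{H} and \eqref{L1},
$$
|f^\eps|\leq a^\eps+l,\qquad a^\eps(u^\eps)^\gamma\leq K,\qquad a^\eps\leq\Delta u^\eps+l.
$$
Fix $\gamma'\in\,]\gamma,\gamma_N[$, a ball $B=B(x,R)\subset\subset\Omega$, and $0<\delta<R$. Let $v^\eps$ be the minorant of $u^\eps$ in $B$ given by Lemma~\ref{minor}. It is bounded in $B(x,R/2)$ independently of $\eps$. Let $a$ be the minimum of $\frac12a^\eps\chi_{\{u^\eps\leq\delta\}}$ and of the density of the absolutely continuous part of $\Delta v^\eps$. Then $a\,(v^\eps)^{\gamma'}\leq K\delta^{\gamma'-\gamma}$.

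We estimate $a$ by Proposition~\ref{key} with the exponent $\gamma'$, and $\frac12a^\eps\chi_{\{u^\eps\leq\delta\}}-a$ by \eqref{m2} with $s=R$. This gives
\begin{equation}\label{small}
\int_{B(x,R/8)\cap\{u^\eps\leq\delta\}}|f^\eps|\leq C_B\,\delta^{\theta(\gamma'-\gamma)}+5\int_{B\cap(\{u^\eps\leq R\}\cup\{l\geq1/R\})}l,
\end{equation}
where $C_B$ depends neither on $\eps$ nor on $\delta$.

\step{Third}
For all but countably many $\delta$, dominated convergence gives
$$
f^\eps w^\eps\chi_{\{u^\eps>\delta\}}\to F(x,u^0)\chi_{\{u^0>\delta\}}\quad\mbox{in }L^1(\Omega).
$$
Letting $\eps\to0$ and then $\delta\to0$ in \eqref{small}, we deduce that
$$
|\sigma|(B(x,R/8))\leq5\int_{B(x,R)}l_R,\qquad\mbox{where }l_R=l\,\chi_{\{u^0\leq R\}\cup\{l\geq1/R\}}.
$$
We multiply by $R^{-N}\phi(x)$, where $\phi\in\mathcal D(\Omega)$, $\phi\geq0$, integrate in $x$, and let $R\to0$. Since $l_R\to l\chi_{\{u^0=0\}}$ in $L^1(\Omega)$, we obtain $|\sigma|\leq Cl\chi_{\{u^0=0\}}$. Thus $\sigma$ is an integrable function which vanishes on $\{u^0>0\}$.

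Finally, if the Laplacian of a function is a measure, its absolutely continuous part vanishes a.e. on each level set of the function \cite[Theorem~1.1]{APR}. Taking absolutely continuous parts in \eqref{lim}, we find $\sigma=0$ a.e. on $\{u^0=0\}$. Theorem~\ref{hom} is proved.
\end{proof}

\section{Proof of Theorem~\ref{wild}}

In this Section $N\geq3$ and $\gamma>\gamma_N$. We first construct a cell in which an arbitrarily small multiple of the singular term absorbs a fixed amount of flux.

\begin{lemma}[The cell]\label{cell}
There are $c_0,c_1\in\,]0,1[$, depending only on $N$ and $\gamma$, such that for every small $\eta>0$ there is $z\in C(\overline B_1)$ with the following properties:
\begin{itemize}
\item[i)] $0\leq z\leq1$, and $z\geq c_1$ for $|x|\geq1/2$;
\item[ii)] $\Delta z-\eta z^{-\gamma}\chi_{\{z>0\}}$ is a nonnegative measure in $B_1$, carried by $\{z>0\}$;
\item[iii)] $c_0\leq\int_{B_{1/2}\cap\{z>0\}}\eta z^{-\gamma}<+\infty$.
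\end{itemize}
\end{lemma}

\begin{proof}
In the first three steps we assume that $\gamma<1$, so that $\beta>1$.

\step{First}
Fix $\alpha$ with $\beta<\alpha<2-b_N$. There is a bounded domain, with Green function $G$, whose harmonic measure $\omega$ has dimension larger than $d=N-2+\alpha$. The set where $\limsup_{r\to0}r^{-d}\omega(B(x,r))=+\infty$ is $\mathcal H^d$-null \cite[Theorem~6.9]{Ma}, so it does not carry $\omega$. Hence there is a compact set $E$ with $\omega(E)>0$ at whose points $G=0$ and $\omega(B(x,r))\leq Cr^d$ for all $r$. By \eqref{mean} and \eqref{mean2}, $G\leq Cr^\alpha$ on $B(x,r)$ for $x\in E$ and $r$ small.

After restricting $E$ and rescaling, we may assume that $E\subset B_{1/8}$ and that the pole lies outside $B_2$. For $A$ large, the subharmonic function
$$
h=\max\{G,\,A(4^{N-2}-|x|^{2-N})\}
$$
equals $G$ in $B_{1/4}$, and equals the second function for $3/8\leq|x|\leq3/2$. Multiplying $h$ by a constant, we may assume that $h\leq1/2$ in $B_{3/2}$. Let $c>0$ be its minimum on $\{3/8\leq|x|\leq3/2\}$.

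Set $\overline z=h*\rho_r+r^\alpha$, where $\rho_r$ is a mollifier supported in $B_r$. Let $\psi$ be smooth with $0\leq\psi\leq1$, equal to $1$ on the $r$-neighbourhood of $E$ and supported in its $2r$-neighbourhood. On $\supp\psi$ we have $\overline z^{\,\gamma}\Delta\overline z\leq Cr^{\alpha(1+\gamma)-2}$. Since $\alpha>\beta$, we can fix $r$ so small that this is at most $\eta$. The smooth function $V=(1-\psi)\Delta\overline z/\overline z\geq0$ vanishes for $7/16\leq|x|\leq1$, and
\begin{equation}\label{super}
\Delta\overline z\leq\eta\overline z^{\,-\gamma}+V\overline z,\qquad\int_{B_1}(\Delta\overline z-V\overline z)=\int\psi\Delta\overline z\geq\Delta h(E)>0.
\end{equation}

\step{Second}
Let $g_n(s)=s^{-\gamma}\vartheta(ns)$, where $\vartheta$ is smooth and nondecreasing, $\vartheta=0$ on $[0,1]$ and $\vartheta=1$ on $[2,+\infty[$. Consider the problem
$$
\Delta z_n=\eta g_n(z_n)+Vz_n\ \mbox{ in }B_1,\qquad z_n=\overline z\ \mbox{ on }\partial B_1.
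$$
For $n$ large, $\overline z$ is a supersolution. If $\eta\leq c^{1+\gamma}\beta(\beta-1)$, the function $\underline z=c\,((|x|-7/16)^+)^\beta\leq\overline z$ is a subsolution. Hence there is a smooth solution with $\underline z\leq z_n\leq\overline z$, and $z_n>0$ by the strong maximum principle. Comparing the normal derivatives of $z_n$ and $\overline z$ on $\partial B_1$ and using \eqref{super}, we get
\begin{equation}\label{flux}
\int_{B_1}\eta g_n(z_n)=\int_{B_1}(\Delta z_n-Vz_n)\geq\Delta h(E).
\end{equation}

\step{Third}
We pass to the limit by means of the classical Bernstein estimate (compare \cite{Ph2,DM}). The function $\xi=z_n^{1/\beta}$ satisfies
$$
\xi\Delta\xi+(\beta-1)|D\xi|^2=k(x,\xi),\qquad k(x,\xi)=\big(\eta\vartheta(n\xi^\beta)+V(x)\xi^2\big)/\beta .
$$
Here $\partial_\xi k\geq0$, while $k$ and $D_xk$ are bounded independently of $n$. At an interior maximum of $p=|D\xi|^2$,
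$$
0\geq\xi^2D\xi\cdot D\Delta\xi\geq\big((\beta-1)p-k\big)p-\xi|D_xk|\sqrt p .
$$
Near $\partial B_1$ the functions $z_n$ are bounded away from zero, so $p$ is bounded there by the usual boundary estimates. Thus $|Dz_n|^2\leq Cz_n^{1-\gamma}$ in $\overline B_1$, with $C$ independent of $n$.

A subsequence of $z_n$ converges uniformly to a function $z$, which satisfies i). Since $\int\Delta z_n\leq C$, Fatou's lemma gives $z^{-\gamma}\chi_{\{z>0\}}\in L^1(B_1)$. For small $\delta$, the test function $\min\{1,(2-z_n/\delta)^+\}$ gives
$$
\limsup_n\int_{\{z_n\leq\delta\}}\eta g_n(z_n)\leq\limsup_n\frac1\delta\int_{\{\delta<z_n<2\delta\}}|Dz_n|^2\leq C\int_{\{\delta\leq z\leq2\delta\}}z^{-\gamma},
$$
which tends to $0$ with $\delta$. Therefore $g_n(z_n)\to z^{-\gamma}\chi_{\{z>0\}}$ in $L^1(B_1)$. This proves ii), the measure being $Vz$. Property iii) follows from \eqref{flux}, since the contribution of $\{|x|\geq1/2\}$ is at most $\eta c_1^{-\gamma}|B_1|$.

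\step{Fourth}
Let now $\gamma\geq1$ and $\eta'=9^{1+\gamma}\eta$. Consider the solution of $\zeta''=\eta'\zeta^{-\gamma}$ with $\zeta(0)=m>0$ and $\zeta'(0)=0$. For $m=1/2$ and $\eta$ small, $\zeta(1)<1$. On the other hand, $\zeta(1)\leq1$ implies $\zeta(1/2)\geq\eta'/8$ and $4\geq\zeta'(1/2)^2=2\eta'\int_m^{\zeta(1/2)}s^{-\gamma}ds$, which is impossible for small $m$. Hence $\zeta(1)=1$ for some $m<1/2$.

Since $\zeta'$ is increasing and concave on $[0,+\infty[$, we have $1/2\leq\zeta'(1)\leq2$, $\zeta'(1/8)\geq1/16$ and $\zeta(3)\leq9$. Set
$$
z(x)=\tfrac19\,\zeta\big(\max\{|x_N|,4|x|-1\}\big)>0 .
$$
Then i) holds. The argument of $\zeta$ is convex and its gradient has norm at least $1$, which gives ii). In $B_{1/4}$ we have $\eta z^{-\gamma}=\zeta''(|x_N|)/9$, which gives iii).
\end{proof}

Let $F$ be as in Theorem~\ref{wild}, and note that it is nondecreasing in $s>0$. We call {\it subsolution} a continuous function $u\geq0$ in $\Omega$ such that $F(x,u)\in L^1_\loc(\Omega)$ and such that the {\it defect}
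$$
\nu=\Delta u+F(x,u)
$$
is a finite nonnegative measure carried by $\{u>0\}$. We set $\Sigma(u)=\supp\nu\cup\{u=0\}$.

\begin{lemma}[Reduction of the defect]\label{red}
There is $\kappa=\kappa(N,\gamma)\in\,]0,1[$ such that, for every subsolution $u$ and every $\tau>0$, there is a subsolution $u'$, with defect $\nu'$, which equals $u$ outside a compact subset of $\Omega$ and satisfies:
\begin{itemize}
\item[i)] $u'\leq u+\tau$ and $\|u'-u\|_{L^1(\Omega)}\leq\tau$;
\item[ii)] $\nu'(\Omega)\leq(1-\kappa)\nu(\Omega)$ and $\|F(x,u')-F(x,u)\|_{L^1(\Omega)}\leq2\nu(\Omega)$;
\item[iii)] $\Sigma(u)\subset\Sigma(u')$, and every point of $\Sigma(u)$ is within distance $\tau$ of $\{u'<\tau\}$.
\end{itemize}
If $\gamma\geq1$ and $u>0$, then $u'>0$.
\end{lemma}

\begin{proof}
We may assume that $\nu\neq0$.

\step{First}
Choose a finite $\tau/2$-net of $\supp\nu$ contained in $\supp\nu\cap\{u>0\}$. Choose a compact set $\mathcal K\subset\{u>0\}$ whose interior contains this net and has measure larger than $\nu(\Omega)/2$. Let $\Lambda$ be a Lipschitz constant of $F(x,\cdot)$ on $[\frac{c_1}{16}\min_{\mathcal K}u,+\infty[$, uniform for $x\in\mathcal K$.

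For $\nu$-a.e. $x$ one has $\liminf_{r\to0}r^{-N}\nu(B(x,r))>0$. Hence there are arbitrarily small $r$ such that
$$
0<\nu(\overline B(x,r))\leq2^{N+1}\nu(\overline B(x,r/2)).
$$
Given $r_0>0$, the Vitali--Besicovitch theorem \cite[Theorem~2.8]{Ma} provides finitely many disjoint closed balls of this kind in $\mathcal K$, of radii at most $r_0$. We can require that they cover at least half of the mass of $\nu$, and that each point of the net is within distance $r_0$ of one of them. Below, $o(1)$ denotes quantities which tend to $0$ with $r_0$, uniformly over the balls.

\step{Second}
Let $B$ be one of these balls, and translate it so that $B=B_r$. We move part of its defect to its centre. Let $\nu_*$ be the restriction of $\nu/2$ to $\overline B_{r/2}$, and let $P=G_B\nu_*$.

If $H$ is the harmonic function in $B$ equal to $u$ on $\partial B$, then $G_B\nu=H-u+G_BF(x,u)$ is continuous and is $o(1)$. Since $P$ and $G_B(\nu-\nu_*)$ are nonnegative and lower semicontinuous, $P$ is continuous and $P=o(1)$. The usual lower bound for the Green function of a ball gives
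\begin{equation}\label{Plow}
P(x)\geq c\,\nu_*(B)\,r^{1-N}(r-|x|).
\end{equation}

Let $\phi(t)=t^{2-N}(1+\sqrt t)$ and $\Phi(x)=\phi(|x|)-\phi(r)$. For $r_0$ small,
$$
-\Delta\Phi\geq\tfrac14|x|^{\frac12-N}\geq\Lambda\Phi\quad\mbox{in }B\setminus\{0\}.
$$
By \eqref{Plow} there is $c'=c'(N)>0$ such that $q=c'\nu_*(B)$ satisfies $q\Phi\leq P$ for $r/2\leq|x|\leq r$. Also $qr^{2-N}\leq CP(0)=o(1)$. Define
$$
y=u+P-q\Phi\ \mbox{ in }B,\qquad y=u\ \mbox{ outside }B,
$$
and define $a$ and $\rho$ by $a=u(0)/8$ and $q\rho^{2-N}=\frac34u(0)$. Then $\rho/r=o(1)$, and in $B$
$$
y=u(0)\Big(1-\tfrac34(\rho/|x|)^{N-2}\big(1+\sqrt{|x|}\big)\Big)+o(1).
$$
Therefore
\begin{equation}\label{levels}
y<0\ \mbox{ for }|x|\leq\rho/2,\qquad y>a\ \mbox{ for }\rho\leq|x|\leq r.
\end{equation}

In $B\cap\{y>c_1a/2\}$ we have $F(x,y)\geq F(x,u)-\Lambda q\Phi$, whence
\begin{equation}\label{ysub}
\Delta y+F(x,y)\geq\nu-\nu_*\geq\nu/2.
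\end{equation}
This inequality persists across $\partial B$. Indeed, on the inner side $P-q\Phi$ is smooth and nonnegative and it vanishes on $\partial B$, so the jump of its normal derivative adds a nonnegative measure.

\step{Third}
We now replace the pole by a cell. Let $z$ be given by Lemma~\ref{cell} for $\eta=2f(0)\rho^2a^{-1-\gamma}=o(1)$, and let $Z(x)=az(x/\rho)$. We may assume that $\frac12f(0)\leq f\leq\frac32f(0)$ in $B$. Since $l\geq0$, the defect of $Z$ in $B_\rho$ is carried by $\{Z>0\}$ and satisfies
\begin{equation}\label{Zsub}
\Delta Z+F(x,Z)\geq\tfrac12f(0)Z^{-\gamma}\chi_{\{Z>0\}}.
\end{equation}
Set $u'=\max\{y,Z\}$ in $B_\rho$ and $u'=y$ in $B\setminus B_\rho$. Do the same in every ball, and set $u'=u$ elsewhere.

By \eqref{levels}, $u'$ is continuous, and $u'=Z$ near $\overline B_{\rho/2}$. In the rest of $\overline B$ we have $u'\geq c_1a$. Near a point where $y=Z$, the monotonicity of $F$, \eqref{ysub} and \eqref{Zsub} show that $\Delta y$ and $\Delta Z$ are both bounded below by the continuous function $-F(x,u')$. The same then holds for the Laplacian of their maximum. Hence $u'$ is a subsolution.

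\step{Fourth}
We have $y\leq u'\leq\max\{y,u\}$ in $B$. Thus $u'\leq u+P$ and $\int_B|u'-u|\leq\int_B(P+q\Phi)\leq Cr^2\nu(B)$, which gives i) for $r_0$ small.

Let $D=F(x,u')-F(x,u)$. In $B$ we have $D^+\leq\Lambda P$ where $u'>0$, and $D^+\leq\max_{\mathcal K}|F(x,u)|$ on $\{u'=0\}\cap B\subset B_\rho$. Summing over the balls, $\int_\Omega D^+=o(1)$. Since $a\rho^{N-2}=q/6$, Lemma~\ref{cell} iii) gives
$$
\int_{B_{\rho/2}}D^-\geq\tfrac12f(0)\int_{B_{\rho/2}\cap\{Z>0\}}Z^{-\gamma}-o(1)|B|\geq\frac{c_0q}{24}-o(1)|B|.
$$
By the choice of the balls, the sum of the numbers $q$ is at least $c'2^{-N-3}\nu(\Omega)$. Hence $\int_\Omega D^-\geq2\kappa\nu(\Omega)-o(1)$ with $\kappa=\kappa(N,\gamma)>0$. Since $u'-u$ has compact support,
$$
0\leq\nu'(\Omega)=\nu(\Omega)+\int_\Omega D^+-\int_\Omega D^-,
$$
and both assertions of ii) follow for $r_0$ small.

Lemma~\ref{cell} iii) also implies that $\min_{\overline B_{1/2}}z\leq C\eta^{1/\gamma}$. Thus each ball contains a point where $u'<\tau$. As $u'=0$ on $\{u=0\}$, this gives the second assertion of iii). Finally, let $x\in\supp\nu$ with $u'(x)>0$. A small neighbourhood of $x$ either meets one of the open sets $\{Z>y\}$, or has $\nu'\geq\nu/2$. By \eqref{Zsub}, it has positive $\nu'$-measure in both cases. Hence $\Sigma(u)\subset\Sigma(u')$.

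The last statement of the lemma holds because $z>0$ when $\gamma\geq1$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{wild}}]
The function $U_0=u^0$ is a subsolution with defect $\nu_0=u^0\mu$. Fix $n\geq1$, and obtain $U_{k+1}$ from $U_k$ by Lemma~\ref{red} with $\tau_k=2^{-k}/n$. Then $\nu_k(\Omega)\leq(1-\kappa)^k\nu_0(\Omega)$. The sequences $U_k$ and $F(x,U_k)-F(x,u^0)$ have summable increments in $L^1(\Omega)$, so they converge in $L^1(\Omega)$ and a.e. Call $u_n$ and $g$ the limits of $U_k$ and $F(x,U_k)$. Then
$$
-\Delta u_n=g,\qquad0\leq u_n\leq u^0+2,\qquad\|u_n-u^0\|_{L^1(\Omega)}\leq2/n.
$$

By continuity, $g=F(x,u_n)$ a.e. on $\{u_n>0\}$. At almost every point of $\{u_n=0\}$ the limit $g(x)$ is finite, while $F(x,s)\to-\infty$ as $s\to0^+$. Hence $U_k(x)=0$ for all large $k$, and $g(x)=0$. Thus $g=F(x,u_n)$ a.e. in $\Omega$. When $\gamma\geq1$ all the $U_k$ are positive, and the same argument shows that $u_n>0$ a.e.

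The function $U_k-u^0$ is continuous with compact support, and the total variation of its Laplacian is at most $(2+2/\kappa)\nu_0(\Omega)$. Therefore it belongs to $H^1_0(\Omega)$, with
$$
\int_\Omega|D(U_k-u^0)|^2\leq\big(\|u^0\|_{L^\infty(\Omega)}+2\big)(2+2/\kappa)\,\nu_0(\Omega).
$$
It follows that $u_n-u^0$ is bounded in $H^1_0(\Omega)$, and so it tends weakly to $0$.

Finally, $\supp\mu\subset\Sigma(U_k)$ and $u_n\leq U_{k+1}+\tau_k$ for every $k$. By Lemma~\ref{red} iii), every point of $\supp\mu$ is within distance $\tau_k$ of an open set on which $u_n<2\tau_k$. This proves the assertion on the essential infimum, and completes the proof of Theorem~\ref{wild}.
\end{proof}

\end{document}
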